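\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\I}{\mathcal I}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[$L^p$-regularity on polynomial pullbacks of the ball]{The $L^p$-regularity problem for the Bergman projection of polynomial pullbacks of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

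\begin{abstract}
We characterize the $L^p$-regularity of the Bergman projection of the domains $\Im w>|F(z)|^2$, for every polynomial map $F$ in every dimension. The projection is bounded exactly when the Bergman spaces interpolate, and it is enough to test this on polynomials. For a family of bounded real-algebraic domains of finite type we compute the exact range of $p$, which is determined by the spectrum of a hypersurface singularity. Every open interval with conjugate rational endpoints occurs.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

For a domain $\Omega$ in a complex Euclidean space, let $A^p(\Omega)$ be the space of holomorphic functions in $L^p(\Omega)$. The \emph{Bergman projection} $P_\Omega$ is the orthogonal projection of $L^2(\Omega)$ onto $A^2(\Omega)$. We write $K_\Omega$ for its kernel and $P^+_\Omega$ for the operator with kernel $|K_\Omega|$. The \emph{$L^p$-regularity problem} asks for the set
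\[
\I(\Omega)=\{p\in(1,\infty): P_\Omega\text{ is bounded in the $L^p$ norm}\},
\]
which is an interval invariant under conjugation of exponents.

It is known that $\I(\Omega)=(1,\infty)$ for strongly pseudoconvex domains \cite{PS}, for pseudoconvex domains of finite type in $\C^2$ \cite{NRSW}, for convex domains of finite type \cite{MS}, and for the further classes studied in \cite{CD}. These results rest on a family of polydiscs adapted to the boundary. Herbort's example \cite{Her} shows that this picture breaks down already for domains defined by sums of squares of monomials; see \cite{NP} for the kernel on the diagonal in that setting. Restricted ranges are known for some singular domains \cite{EM,BCEM,HW} and for worm domains \cite{BS}. We refer to \cite{Zey} for a survey.

Continuing \cite{BCEM,DM}, Chakrabarti and Monguzzi \cite{CM} proved that $\I(\Omega)=(1,\infty)$ when $\Omega$ is the quotient of the ball of $\C^2$ by a finite unitary reflection group. The question behind their work is which features of a domain determine $\I(\Omega)$. Here we answer it for a class of domains that lie \emph{above} the ball instead of below it. No covering group is needed, there is no restriction on the dimension or on the rank of the Levi form, and the range of $p$ varies from one domain to another.

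\subsection{Pullbacks of the ball}
Let $F:\C^n\to\C^N$ be a polynomial map. Call a smooth function $\Phi:\C^N\to\mathbb R$ \emph{admissible} if the eigenvalues of its real Hessian stay in a compact subset of $(0,\infty)$. Set
\[
\U(\Phi,F)=\{(z,w)\in\C^n\times\C:\Im w>\Phi(F(z))\}.
\]
For $\Phi(\zeta)=|\zeta|^2$ we write $\U_F$. This is the preimage of the Siegel realization of the ball under $(z,w)\mapsto(F(z),w)$, and it is the polynomial case of Kohn's \emph{special domains} \cite{Koh}. It is pseudoconvex, and of finite type when the fibres of $F$ are finite. If $N=n$ and $F$ is proper, it is a ramified covering of the ball, in general not a normal one. We also consider the domains
\[
\Omega_F=\{(z,w)\in\C^n\times\C:|F(z)|^2+|w|^2<1\}.
\]

\subsection{Main Results}
From now on $2<p<\infty$ and $1/p+1/q=1$, except when we describe the sets $\I$. For $t\in\Z$, $a\in\C^N$ and $r>0$ put
\[
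J_t(h)=\max\big(2^t\|h\|_p,\,2^{-t}\|h\|_q\big),\qquad \rho_{a,r}(z)=\frac{|F(z)-a|}{r}.
\]

\begin{theorem}\label{thm:main}
Let $F$ be any polynomial map, let $\Phi$ be admissible, and let $\U=\U(\Phi,F)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $P_\U$ is bounded on $L^p(\U)$.
\item[(b)] $P^+_\U$ is bounded on $L^p(\U)$.
\item[(c)] $A^2(\U)$ is the real interpolation space $(A^q(\U),A^p(\U))_{1/2,2}$. That is, every $G\in A^2(\U)$ is a sum $\sum_{t\in\Z}G_t$ of holomorphic functions with $\sum_tJ_t(G_t)^2\le C\|G\|_2^2$.
\item[(d)] For every $d\in\mathbb N$ there is $C_d$ with the following property. If $a\in F(\C^n)$, $r>0$ and $\rho=\rho_{a,r}$, then every polynomial $g$ on $\C^n$ with $\|(1+\rho)^{-d}g\|_2\le1$ is a sum $\sum_{t\in\Z}g_t$ of entire functions with
\[
\sum_tJ_t\big(e^{-\rho^2}g_t\big)^2\le C_d .
\]
\end{enumerate}
\end{theorem}

Condition (d) involves no kernel and no projection. It says that, near each set $\{|F-a|<r\}$, polynomials of bounded degree split into pieces that satisfy the reverse H\"older inequality $\|h\|_p\|h\|_q\lesssim\|h\|_2^2$. It takes the place of the test on monomials used for Reinhardt domains.

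The implication from (a) to (c) holds on any domain. For the relations between projections, interpolation and atomic decompositions on homogeneous domains, see \cite{BGN,CP}. The main point here is that (d) implies (b). Even the equivalence of (a) and (b) fails on tubes over light cones \cite{BBPR}.

\begin{corollary}\label{cor:inv}
\begin{enumerate}
\item[(i)] $\I(\U(\Phi,F))$ does not depend on $\Phi$. It depends on $F$ only through the function $|F(z)-F(z')|$, up to bounded factors.
\item[(ii)] Suppose that the components of $F$ are weighted homogeneous of one degree and that $F^{-1}(0)=\{0\}$, so that $\Omega_F$ is bounded. Then $P_{\Omega_F}$ is bounded on $L^p$ if and only if $P^+_{\Omega_F}$ is, if and only if \textup{(d)} holds.
\end{enumerate}
\end{corollary}

The criterion yields exact ranges. Let $m\ge1$, $b,k\ge2$ and $M>k$ be integers. Let $f$ be a homogeneous polynomial of degree $k$ on $\C^m$ with $\nabla f\neq0$ outside the origin. Set
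\[
A=bk-k-mb,\qquad S=\{ik+lb: i,l\in\Z_{\ge0}\},\qquad
\theta=\begin{cases}1&\text{if }A\le0,\\ \min_{j\in S}|1-j/A|&\text{if }A>0.\end{cases}
\]

\begin{theorem}\label{thm:range}
Let $\Omega$ be either of the following domains in $\C^m\times\C\times\C$:
\[
\{\Im w>|y^b-f(z)|^2+|z|^{2M}\},\qquad \{|w|^2+|y^b-f(z)|^2+|z|^{2M}<1\}.
\]
Then $\I(\Omega)=\{2\}\cup\{p:|1-2/p|<\theta\}$.
\end{theorem}

The second domain is bounded and pseudoconvex, with smooth real-algebraic boundary, hence of finite type. The number $\theta$ is an invariant of the singularity $y^b=f(z)$. Its spectrum $\mathrm{Sp}$ consists of the numbers $(j+mb+k)/(bk)$, where $j$ runs over the weighted degrees of the Milnor algebra. Thus $A\le0$ means that $\min\mathrm{Sp}\ge1$, which is the log canonical case. Otherwise
\[
\theta=\frac{\operatorname{dist}(1,\mathrm{Sp})}{1-\min\mathrm{Sp}} .
\]

\begin{exmp}
For odd $b\ge3$, the domain $\{|w|^2+|y^b-z^2|^2+|z|^6<1\}$ is a ramified covering of the ball of $\C^3$, and $\theta=1/(b-2)$. The cusp $b=3$ gives the range $(1,\infty)$. For $b=5$ the range is exactly $(3/2,3)$.
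\end{exmp}

\begin{corollary}\label{cor:rational}
For every rational $\theta\in[0,1]$ there is a bounded pseudoconvex domain $\Omega$ with smooth real-algebraic boundary such that $\I(\Omega)=\{2\}\cup\{p:|1-2/p|<\theta\}$.
\end{corollary}

We end with the idea of the proof and its limits. The pieces in (d) give frames in the weighted Fock spaces obtained by Fourier transform in $w$. Each frame element has a position in $\C^N$ and a level $t$, which records the volume it occupies. Levels at one position may be arbitrarily far apart, but over a ball they form boundedly many clusters. This is enough to invert the Gram matrix without losing its decay in $t$. The argument uses the invariance of $\U$ under translation of $\Re w$, and bounded domains are reached only through local models of this form. In our examples the $g_t$ are polynomials; we do not know whether they can always be so chosen.

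The constants $c,C$, and those implicit in $\lesssim$ and $\approx$, may vary from line to line. They never depend on a centre or a radius.

\section{Preliminary results}

Multiplying $F$ by a constant does not affect (d). We may therefore assume that the Hessian of $\Phi$ lies between $2I$ and $2\kappa I$. For $x\in\C^N$ set
\[
\ell_x(\zeta)=\Phi(x)+2\sum_j\partial_j\Phi(x)(\zeta_j-x_j),\qquad Q_x=\Phi-\Re\ell_x .
\]
Then $|\zeta-x|^2\le Q_x(\zeta)\le\kappa|\zeta-x|^2$. Replacing $\Phi$ by some $Q_a$ changes neither $\kappa$ nor the functions $Q_x$. Moreover, $(z,w)\mapsto(z,w-i\ell_a(F(z)))$ is a volume preserving biholomorphism of $\U(\Phi,F)$ onto $\U(Q_a,F)$.

H\"older's inequality gives
\begin{equation}\label{eq:orth}
\int|hh'|\le2^{-|t-t'|}J_t(h)J_{t'}(h').
\end{equation}
In particular $\|h\|_2\le J_t(h)$ and $\|\sum_th_t\|_2^2\le3\sum_tJ_t(h_t)^2$. So the series in (c) and (d) converge in the corresponding $L^2$ norms.

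\begin{lemma}\label{lem:nec}
On any domain, \textup{(a)} implies \textup{(c)}. On $\U$, \textup{(c)} implies \textup{(d)}.
\end{lemma}

\begin{proof}
Since $L^2=(L^q,L^p)_{1/2,2}$, the $J$-method \cite[Chapters 3 and 5]{BL} writes any $G\in A^2$ as $\sum h_t$ with $\sum J_t(h_t)^2\lesssim\|G\|_2^2$. Under (a) the projection is bounded on $L^p$ and on $L^q$, and we apply it to each $h_t$.

Now assume (c) and fix $a,r$. Replace $\Phi$ by $Q_a$ and $w$ by $w/r^2$. The domain becomes $\{\Im w>Q(z)\}$ with $\rho^2\le Q\le\kappa\rho^2$. Property (c) persists with a comparable constant, because a constant factor in the measure is compensated by a shift of $t$.

Let $H\in A^s$ with $s\in\{q,2,p\}$. Define
\[
RH(z)=\int_{\Im w=v}H(z,w)\,(w+i)^{-2}e^{-iw/\kappa}\,dw,\qquad v>Q(z).
\]
By the mean value inequality, $H(z,\cdot)$ is bounded on $\{\Im w\ge v\}$, locally uniformly in $z$. Hence $RH$ is independent of $v$ and entire. Averaging over $Q(z)<v<Q(z)+1$ and using H\"older's inequality, we get $\|e^{-\rho^2}RH\|_s\lesssim\|H\|_s$.

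If $g$ is as in (d), then $G=g(z)(w+i)^{-d-2}$ satisfies $\|G\|_2\lesssim1$. By the residue theorem $RG=\gamma g$, with $\gamma\ne0$ depending only on $d$ and $\kappa$. Take $g_t=\gamma^{-1}RG_t$.
\end{proof}

We use H\"ormander's theorem in the following form (see \cite{Blo}). Let $\varphi$ be plurisubharmonic on $\C^n$. Let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form with $i\bar\alpha\wedge\alpha\le H\,i\partial\bar\partial\varphi$, where $H\geq0$ is locally bounded. Then $\bar\partial u=\alpha$ has a solution with $\int|u|^2e^{-\varphi}\le\int He^{-\varphi}$.

Let $\chi\in C_c^\infty(\C^N)$. Let $\psi$ be continuous and plurisubharmonic on $\C^N$, and smooth with Levi form at least $\gamma|\cdot|^2$ near the support of $\chi$. Take $\varphi=\psi\circ F$ and $\alpha=g\,\bar\partial(\chi\circ F)$. We find that for each entire $g$ there is an entire $\tilde g$ with
\begin{equation}\label{eq:hor}
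\int|\chi(F)g-\tilde g|^2e^{-\psi(F)}\le\gamma^{-1}\int|\nabla\chi(F)|^2|g|^2e^{-\psi(F)} .
\end{equation}
No assumption on the rank of $F$ is needed.

For fixed $\rho=\rho_{a,r}$, write $\|g\|_{(c)}=\|e^{-c\rho^2}g\|_2$. Let $\mathcal P_d$ be the Hilbert space of entire functions with norm $\|(1+\rho)^{-d}g\|_2$. Its elements are polynomials of degree at most $d\deg F$, so its dimension does not depend on $a$ or $r$.

\begin{lemma}\label{lem:approx}
For each $\varepsilon>0$ there are $d$ and $C$ such that every entire $g$ with $\|g\|_{(1/8)}\le1$ satisfies $\|g-\tilde g\|_{(1/4)}\le\varepsilon$ for some $\tilde g$ of norm at most $C$ in $\mathcal P_d$.
\end{lemma}

\begin{proof}
Let $L$ be a large integer and $s=|\zeta-a|/r$. Set $\psi=s^2/4$ for $s\le2L$, and $\psi=L^2(1+2\log(s/2L))$ for $s\ge2L$. This function is plurisubharmonic, and $\psi\le s^2/4$. Choose $\chi$ equal to $1$ for $s\le L$, supported in $\{s<2L\}$, with $0\le\chi\le1$ and $|\nabla\chi|\lesssim(Lr)^{-1}$. By \eqref{eq:hor},
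\[
\|g-\tilde g\|_{(1/4)}\lesssim L^{-1}+e^{-L^2/8},\qquad \int|\tilde g|^2e^{-\psi(F)}\lesssim1 .
\]
Take $d=L^2$.
\end{proof}

The next lemma is of Wiener type, in the spirit of \cite{Jaf,Gro}. Its weight $2^{|t_\lambda-t_\mu|}$ is exponential, and hypothesis (ii) is what allows this. The proof combines Brandenburg's trick \cite{Bra} with a pigeonhole argument like the one used for products of matrices in \cite{Boc}.

\begin{lemma}\label{lem:wiener}
Let $D\ge3$ be an integer. Let $\Lambda$ be a countable set, with points $x_\lambda\in\C^N$ and integers $t_\lambda$ for $\lambda\in\Lambda$. Suppose that for every ball of radius $R\ge2$:
\begin{enumerate}
\item[(i)] at most $DR^{2N}$ indices have $x_\lambda$ in the ball;
\item[(ii)] among any $D+1$ such indices, two satisfy $|t_\lambda-t_\mu|\le D\log R$.
\end{enumerate}
Let $B$ be a matrix with $|B_{\lambda\mu}|\le De^{-|x_\lambda-x_\mu|}2^{-|t_\lambda-t_\mu|}$, invertible on $\ell^2(\Lambda)$ with $\|B^{-1}\|\le D$. Then for every $s>0$,
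\[
|(B^{-1})_{\lambda\mu}|\le C(s,D,N)\,(1+|x_\lambda-x_\mu|)^{-s}\,2^{-|t_\lambda-t_\mu|}.
\]
\end{lemma}

\begin{proof}
Choose $c>0$ and $\gamma\in(0,1)$, depending on $D$ and $N$, so that $T=I-cB^*B$ has norm at most $\gamma$ on $\ell^2$. For $\omega(\xi)=e^{\xi/2}$, $e^{\xi/4}$ or $(1+\xi)^s$, the norm
\[
\|X\|_\omega=\sup_\lambda\sum_\mu|X_{\lambda\mu}|\,2^{|t_\lambda-t_\mu|}\,\omega(|x_\lambda-x_\mu|)
\]
is submultiplicative. By (i), $\|T\|_{e^{\xi/2}}\le C_1$ for some $C_1\geq1$. Write $T^k=U_k+V_k$, where $U_k$ keeps the entries with $|x_\lambda-x_\mu|\le Lk$. Then $\|V_k\|_{e^{\xi/4}}\le C_1^ke^{-Lk/4}$. Fix $L\geq2$ so that $C_1^De^{-L/4}\le\gamma^D$. Expanding $(U_k+V_k)^D$ telescopically gives
\[
\|T^{Dk}-U_k^D\|_{e^{\xi/4}}\le D\gamma^{Dk}.
\]

Let $a_k$ be the larger of $\gamma^k$ and $\sup_{\lambda,\mu}|(T^k)_{\lambda\mu}|2^{|t_\lambda-t_\mu|}$. An entry of $U_k^D$ is a sum over at most $Ck^C$ chains $\lambda_0,\dots,\lambda_D$, all lying in a ball of radius $DLk$. By (ii), each chain has positions $i<j$ with $|t_{\lambda_i}-t_{\lambda_j}|\le D\log(DLk)$. So $2^{|t_{\lambda_0}-t_{\lambda_D}|}$ is at most $Ck^C$ times the product of the weights $2^{|t_{\lambda_\nu}-t_{\lambda_{\nu+1}}|}$ of the steps outside the segment from $i$ to $j$. Each outside step, together with its weight, contributes at most $a_k$. There is at least one inside step, and each of these contributes at most $\|T^k\|\le\gamma^k\le a_k$. Hence
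\[
a_{Dk}\le Ck^C\gamma^ka_k^{D-1}.
\]

For $k=D^i$ put $\beta_i=\log(a_k/\gamma^k)$. Then $\beta_{i+1}\le(D-1)\beta_i+C(i+1)$, so $\beta_i\lesssim(D-1)^i$. Therefore $a_k\le\gamma^{k/2}$ for all large $k=D^i$, and
\[
\|T^k\|_{(1+\xi)^s}\le C_sk^{2N+s}\gamma^{k/2}+C_s\gamma^{Dk}.
\]
Fix $k$ so that this is at most $1/2$. The conclusion follows from
\[
B^{-1}=c\,(I+T+\dots+T^{k-1})(I-T^k)^{-1}B^*.\qedhere
\]
\end{proof}

\section{Bounds on $K_\U$}

In this section we assume (d), until the proof of Theorem \ref{thm:main}. Let $V=F(\C^n)$. We first reduce the infinitely many pieces in (d) to boundedly many.

\begin{lemma}\label{lem:atoms}
For each $\varepsilon>0$ there are $C,c_0>0$ with the following property. For $x\in V$, $r>0$ and $\rho=\rho_{x,r}$, there are at most $C$ entire functions $g_\lambda$ and integers $t_\lambda$ such that
\begin{equation}\label{eq:atoms}
J_{t_\lambda}\big(e^{-\rho^2/8}g_\lambda\big)\le1,\qquad\|g_\lambda\|_{(1/4)}\ge c_0,
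\end{equation}
and every entire $g$ with $\|g\|_{(1/8)}\le1$ satisfies $\|g-\sum c_\lambda g_\lambda\|_{(1/4)}\le\varepsilon$ for suitable $|c_\lambda|\le C$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:approx} it suffices to approximate, to any prescribed accuracy, each element $g$ of an orthonormal basis of $\mathcal P_d$. Condition (d) with radius $3r$ gives $g=\sum\beta_th_t$, where $J_t(e^{-\rho^2/8}h_t)\le1$, $\beta_t\geq0$ and $\sum\beta_t^2\lesssim1$. Keep those $h_t$ with $\|h_t\|_{(1/4)}\ge c_0$. By \eqref{eq:orth}, the squared $(1/4)$-norm of the sum of the other terms is at most
\[
\sum_{t,t'}\beta_t\beta_{t'}\min(2^{-|t-t'|},c_0^2)\le c_0\sum_{t,t'}\beta_t\beta_{t'}2^{-|t-t'|/2}\lesssim c_0 .
\]
This is as small as we wish.

To count the terms kept, apply Lemma \ref{lem:approx} with accuracy $c_0/2$ and call the resulting exponent $d'$. Let $\Pi$ be the orthogonal projection onto $\mathcal P_{d'}$ for the $(1/4)$-norm. Each term kept has $\|\Pi h_t\|_{(1/4)}\ge c_0/2$. By \eqref{eq:orth} the Gram matrix of the $h_t$ has norm at most $3$, so $\sum_t\|\Pi h_t\|_{(1/4)}^2\le3\dim\mathcal P_{d'}$. This bounds the number of terms.
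\end{proof}

For $\tau>0$ let $H_\tau$ be the space of functions in $L^2(\C^n)$ of the form $ge^{-\tau\Phi(F)/2}$ with $g$ entire. Let $k_\tau$ be the kernel of the orthogonal projection onto $H_\tau$.

Let $L\ge1$ and $\varepsilon>0$ be constants, to be fixed in the next proposition. For each $r\in2^\Z$ choose a maximal $Lr$-separated subset $X_r$ of $V$. Let $\Lambda_r$ index the functions given by Lemma \ref{lem:atoms} at all the points of $X_r$. For $\lambda\in\Lambda_r$, let $x_\lambda$ be the corresponding point, and put $\rho_\lambda=\rho_{x_\lambda,r}$. For $r^{-2}\le\tau\le8r^{-2}$ define
\[
E_x=\exp\big(\tau(\ell_x(F)-\Phi(F))/2\big),\qquad e_\lambda=g_\lambda E_{x_\lambda}\in H_\tau .
\]
Note that $|E_x|=e^{-\tau Q_x(F)/2}\le e^{-\rho_{x,r}^2/2}$. By \eqref{eq:orth} and \eqref{eq:atoms}, the Gram matrix $G_{\lambda\mu}=\langle e_\mu,e_\lambda\rangle$ satisfies
\begin{equation}\label{eq:gram}
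|G_{\lambda\mu}|\le e^{-c|x_\lambda-x_\mu|^2/r^2}\,2^{-|t_\lambda-t_\mu|}.
\end{equation}
Hence $\mathcal A(c_\lambda)=\sum c_\lambda e_\lambda$ defines a bounded map $\mathcal A:\ell^2(\Lambda_r)\to H_\tau$, and $G=\mathcal A^*\mathcal A$.

\begin{proposition}\label{prop:frame}
One can fix $L$ and $\varepsilon$ so that every $h\in H_\tau$ equals $\sum c_\lambda e_\lambda$ with $\sum|c_\lambda|^2\lesssim\|h\|_2^2$. The choices and the constants depend on $\Phi$ only through $\kappa$.
\end{proposition}

\begin{proof}
Write $\rho_x=\rho_{x,r}$ for $x\in X_r$. Choose smooth functions $\chi_x$ supported in $B(x,2Lr)$, with $0\le\chi_x\le1$, $|\nabla\chi_x|\lesssim(Lr)^{-1}$ and $\sum\chi_x=1$ on $V$.

Let $\psi_x$ be the supremum of the affine functions tangent to $Q_x$ at points of $B(x,2Lr)$. It is convex and equals $Q_x$ on that ball. Everywhere it satisfies
\[
\psi_x(\zeta)\le\min\big(Q_x(\zeta),\,4\kappa Lr|\zeta-x|\big).
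\]
With $y=\rho_x/L$, it follows that $\tau(Q_x-\psi_x)(F)\ge\max(0,y^2-4\kappa y)$. Therefore
\begin{equation}\label{eq:sum}
\sum_{x\in X_r}e^{-\tau(Q_x-\psi_x)(F)}\lesssim1,
\end{equation}
with a constant independent of $L$.

Write $h=h_xE_x$ with $h_x$ entire, and set $m_x^2=\int_{\rho_x<2L}|h|^2$. Then $\sum m_x^2\lesssim\|h\|_2^2$. By \eqref{eq:hor} we have $\chi_x(F)h_x=\tilde h_x+u_x$, where $\tilde h_x$ is entire and
\[
\int|u_x|^2e^{-\tau\psi_x(F)}\lesssim L^{-2}m_x^2,\qquad\int|\tilde h_x|^2e^{-\tau\psi_x(F)}\lesssim m_x^2 .
\]
The Cauchy--Schwarz inequality and \eqref{eq:sum} give $\|\sum u_xE_x\|_2\lesssim L^{-1}\|h\|_2$. Fix $L$ so that this norm is at most $\|h\|_2/4$.

Since $\psi_x$ grows at most linearly, $\|e^{-\rho_x^2/8}\tilde h_x\|_2\le C_Lm_x$. By Lemma \ref{lem:atoms},
\[
\tilde h_x=\sum_{x_\lambda=x}c_\lambda g_\lambda+u'_x,\qquad |c_\lambda|\le C_{L,\varepsilon}m_x,\qquad\|e^{-\rho_x^2/4}u_x'\|_2\le\varepsilon C_Lm_x .
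\]
As $\sum_xe^{-\rho_x^2/2}\lesssim1$, we get $\|\sum u'_xE_x\|_2\lesssim\varepsilon C_L\|h\|_2$. Fix $\varepsilon$ so that this norm is also at most $\|h\|_2/4$. Then $\|h-\sum c_\lambda e_\lambda\|_2\le\|h\|_2/2$. The remainder lies in $H_\tau$, and we iterate.
\end{proof}

The next step is the one that uses (d) at all radii together.

\begin{lemma}\label{lem:levels}
The points $x_\lambda/r$ and the integers $t_\lambda$, for $\lambda\in\Lambda_r$, satisfy hypotheses \textup{(i)} and \textup{(ii)} of Lemma \ref{lem:wiener}, with $D$ independent of $r$.
\end{lemma}

\begin{proof}
Hypothesis (i) is clear. For (ii), we claim that each $\lambda\in\Lambda_r$ has a \emph{successor} $\mu\in\Lambda_{2r}$, meaning that
\[
|x_\mu-x_\lambda|\le Cr\qquad\text{and}\qquad|t_\mu-t_\lambda|\le C .
\]
Take $\tau=(2r)^{-2}$ and $h=g_\lambda E_{x_\lambda}\in H_\tau$. Then $|h|\le e^{-\rho_\lambda^2/8}|g_\lambda|$, so $J_{t_\lambda}(h)\le1$. The two inequalities in \eqref{eq:atoms} show that $h'=h\,\mathbf 1_{\{\rho_\lambda\le C\}}$ has $\|h'\|_2\gtrsim1$ if $C$ is large. Expand $h$ by Proposition \ref{prop:frame} at radius $2r$. By \eqref{eq:orth},
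\[
1\lesssim\langle h,h'\rangle\lesssim\sum_{\mu\in\Lambda_{2r}}|\langle e_\mu,h'\rangle|\lesssim\sum_{\mu\in\Lambda_{2r}}e^{-c|x_\mu-x_\lambda|^2/r^2}\,2^{-|t_\mu-t_\lambda|}.
\]
If there were no successor for a large $C$, the last sum would be too small. This proves the claim.

Now start from the indices in a ball of radius $Rr$ and pass to successors $\nu=\lceil\log_2R\rceil$ times. Each level changes by at most $C\nu$. We arrive at indices of $\Lambda_{2^\nu r}$ in a ball of radius $C2^\nu r$, and there are boundedly many of these. Two indices with the same final successor have levels differing by at most $2C\nu$. The pigeonhole principle gives (ii).
\end{proof}

Set $\sigma(z,z')=\Im\ell_{F(z')}(F(z))$ and $\tilde k_\tau=e^{-i\tau\sigma/2}k_\tau$.

\begin{proposition}\label{prop:fock}
For each $r\in2^\Z$ there is a kernel $M_r\geq0$ on $\C^n\times\C^n$, whose operator norm on $L^p(\C^n)$ is bounded independently of $r$, such that
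\[
|(\tau\partial_\tau)^\nu\tilde k_\tau(z,z')|\le M_r(z,z'),\qquad\nu=0,1,2,\quad r^{-2}\le\tau\le8r^{-2}.
\]
\end{proposition}

\begin{proof}
Fix $z'$ and put $a=F(z')$. Replacing $\Phi$ by $Q_a$ multiplies $H_\tau$ by $e^{-i\tau\Im\ell_a(F)/2}$. It therefore replaces $k_\tau(z,z')$ by $\tilde k_\tau(z,z')$, and it does not change the functions $g_\lambda$. So we may assume that $\Phi=Q_a$. Then
\[
|\ell_x(\zeta)-\Phi(\zeta)|\lesssim|\zeta-x|^2+|x-a|\,|\zeta-x| .
\]
With $\omega_\lambda=1+|x_\lambda-a|/r$, this gives
\begin{equation}\label{eq:der}
|(\tau\partial_\tau)^\nu e_\lambda|\lesssim\omega_\lambda^\nu\,|g_\lambda|e^{-\rho_\lambda^2/3},\qquad\nu\le2 .
\end{equation}

Let $\mathcal M_\nu$ be the class of matrices that satisfy, for every $s$ and uniformly in $a,r,\tau$,
\[
|X_{\lambda\mu}|\le C_s\,\omega_\mu^\nu\,(1+|x_\lambda-x_\mu|/r)^{-s}\,2^{-|t_\lambda-t_\mu|}.
\]
Then $\mathcal M_\nu\mathcal M_{\nu'}\subset\mathcal M_{\nu+\nu'}$. By \eqref{eq:der} and \eqref{eq:orth}, $(\tau\partial_\tau)^\nu G\in\mathcal M_\nu$.

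By Proposition \ref{prop:frame}, the spectrum of $G$ lies in $\{0\}\cup[c,C]$. The projection onto $H_\tau$ is $\mathcal AG^\dagger\mathcal A^*$, where
\[
G^\dagger=\frac1{2\pi i}\oint\xi^{-1}(\xi-G)^{-1}\,d\xi
\]
and the contour is fixed and surrounds $[c,C]$ but not $0$. Lemmas \ref{lem:wiener} and \ref{lem:levels}, with \eqref{eq:gram}, show that $R_\tau=(\xi-G)^{-1}$ belongs to $\mathcal M_0$.

Divide the identity $R_{\tau'}-R_\tau=R_{\tau'}(G_{\tau'}-G_\tau)R_\tau$ by $\tau'-\tau$. By dominated convergence, $\partial_\tau R=R(\partial_\tau G)R$ entry by entry, and we may differentiate once more in the same way. Thus $(\tau\partial_\tau)^\nu G^\dagger\in\mathcal M_\nu$ for $\nu\le2$.

Now
\[
\tilde k_\tau(z,z')=\sum_{\lambda,\mu}e_\lambda(z)\,G^\dagger_{\lambda\mu}\,\ol{e_\mu(z')} .
\]
For fixed $z$, the mean value inequality and \eqref{eq:atoms} show that the right side of \eqref{eq:der} decays like a Gaussian in $x_\lambda$. So the series may be differentiated term by term. Since $\omega_\mu=1+\rho_\mu(z')$, we obtain the required bound with
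\[
M_r(z,z')=C\sum_{\lambda,\mu}\frac{2^{-|t_\lambda-t_\mu|}}{(1+|x_\lambda-x_\mu|/r)^{2N+1}}\,\hat e_\lambda(z)\,\hat e_\mu(z'),\qquad\hat e_\lambda=|g_\lambda|e^{-\rho_\lambda^2/4}.
\]
This kernel does not involve $a$.

Finally, let $v\in L^p$ and $v'\in L^q$ be nonnegative. By \eqref{eq:atoms},
\[
\int\hat e_\mu v\le2^{t_\mu}\|e^{-\rho_\mu^2/8}v\|_p,\qquad\int\hat e_\lambda v'\le2^{-t_\lambda}\|e^{-\rho_\lambda^2/8}v'\|_q .
\]
The norms on the right form sequences in $\ell^p$ and $\ell^q$, of size $\lesssim\|v\|_p$ and $\lesssim\|v'\|_q$. The factor $2^{t_\mu-t_\lambda}$ is absorbed by $2^{-|t_\lambda-t_\mu|}$. Schur's test completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (b) implies (a). By Lemma \ref{lem:nec}, it remains to deduce (b) from (d). Use the coordinates $z$, $u=\Re w$ and $\delta=\Im w-\Phi(F(z))$, which preserve volume. The Paley--Wiener theorem in $w$ gives the standard formula (see \cite{Has})
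\[
K_\U=\frac1{4\pi}\int_0^\infty\tau\,e^{i\tau(u-u'+\sigma(z,z'))/2}\,e^{-\tau(\delta+\delta')/2}\,\tilde k_\tau(z,z')\,d\tau .
\]
Insert a partition of unity $\sum_{r\in2^\Z}\chi(r^2\tau)=1$ with $\chi\in C_c^\infty(1,8)$, and integrate by parts twice in each piece. By Proposition \ref{prop:fock},
\[
|K_\U|\lesssim\sum_{r\in2^\Z}r^{-4}e^{-(\delta+\delta')/(4r^2)}\,\frac{M_r(z,z')}{\big(1+r^{-2}|u-u'+\sigma(z,z')|\big)^2}.
\]
By the inequalities of Young and Minkowski, the last fraction is the kernel of an operator of norm $\lesssim r^2$ on $L^p(\C^n\times\mathbb R)$. We are left with the kernel
\[
\sum_{r\in2^\Z}r^{-2}e^{-(\delta+\delta')/(4r^2)}\lesssim\frac1{\delta+\delta'},
\]
which is bounded on $L^p(0,\infty)$ by Hilbert's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
Condition (d) involves only the functions $|F(z)-F(z_0)|/r$. Bounded factors in these are absorbed by a change of $r$. This proves (i).

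For (ii), let $m_j>0$ be the weight of $z_j$ and let $e$ be the degree. For $|\alpha|=1$, the Cayley map
\[
(z,w)\mapsto\Big(\big(z_j(1+\alpha w)^{-m_j/e}\big)_j,\ i\,\frac{1-\alpha w}{1+\alpha w}\Big)
\]
sends $\Omega_F$ biholomorphically onto $\U_F$. Its Jacobian is bounded above and below on $W_\alpha=\Omega_F\cap\{|1+\alpha w|\ge1/2\}$. Any two points of $\Omega_F$ lie in a common $W_\alpha$ with $\alpha^3=1$. By the transformation rule for the kernel, (b) for $\U_F$ implies that $P^+_{\Omega_F}$ is bounded.

Conversely, suppose that $P_{\Omega_F}$ is bounded. Then so is $\mathbf 1_WP_{\U_F}\mathbf 1_W$, where $W$ is the image of $W_1$. The set $W$ contains all points of $\U_F$ near $0$. The dilations $((s^{m_j}z_j)_j,s^{2e}w)$ are automorphisms of $\U_F$ with constant Jacobian. So the same bound holds for all dilates of $W$, and (a) follows.
\end{proof}

\section{Computation of the range}

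We now prove Theorem \ref{thm:range}. Let $\Psi$ be the Veronese map of degree $M$ on $\C^m$, normalized so that $|\Psi(z)|=|z|^M$. Put
\[
F(z,y)=(u,\Psi(z)),\qquad u=y^b-f(z).
\]
The two domains are then $\U_F$ and $\Omega_F$. Below, $\omega$ and $\omega'$ run over the $M$-th roots of unity. Outside the origin, $\Psi$ is an immersion whose fibres are the sets $\{\omega z\}$. By homogeneity and compactness,
\begin{equation}\label{eq:veronese}
|\Psi(z)-\Psi(z_0)|\approx(|z|+|z_0|)^{M-1}\min_\omega|z-\omega z_0| .
\end{equation}
All polynomials below have bounded degree. We freely use that enlarging a ball by a factor $R\geq1$ multiplies the supremum of such a polynomial by at most $CR^C$.

Fix $r>0$, $a=(u_0,\Psi(z_0))$ and an integer $0\le i<b$. For functions $g$ on $\C^m$ and $s\in\{q,2,p\}$ set
\[
Y=(r+|u_0+f|)^{1/b},\qquad N_s(g;E)=\Big(r^2\int_E|g|^s\,Y^{si+2-2b}\Big)^{1/s},\qquad N_s(g)=N_s(g;\C^m).
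\]
For a ball $B$, let $Y_B=\sup_BY$ and $v_B=r^2|B|\,Y_B^{2-2b}$.

\begin{lemma}\label{lem:int}
Let $g$ be a polynomial.
\begin{enumerate}
\item[(i)] Let $B=B(z_1,\delta)$, where either $\delta\le|z_1|/2$, or $z_1=0$ and $\delta^k\le r+|u_0|$. Then
\[
N_s(g;B)\approx v_B^{1/s}\,Y_B^i\sup_B|g| .
\]
\item[(ii)] For every $\delta>0$,
\[
N_s(g;B(0,\delta))^s\approx r^2\sum_\lambda\lambda^{2m}\,(r+|u_0|+\lambda^k)^{(si+2-2b)/b}\sup_{|z|\le\lambda}|g|^s .
\]
Here $\lambda$ takes the value $\delta$, and those values $\delta/2,\delta/4,\dots$ for which $\lambda^k\ge r+|u_0|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Both $|g|$ and $|u_0+f|$ are comparable to their suprema on half of $B$, by the Remez inequality. This gives the lower bound. Put $H=Y_B^b$. Since $(si+2-2b)/b>-2$, the upper bound follows if $E=\{z\in B:Y^b\le\varepsilon H\}$ has measure $\lesssim\varepsilon^2|B|$ for small $\varepsilon$.

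We claim that $|\nabla f|\gtrsim H/\delta$ on $E$. Suppose $E\neq\emptyset$, so that $r\le\varepsilon H$. In the first case, $f$ then oscillates by at least $H/2$ on $B$, and $|\nabla f|\approx|z_1|^{k-1}$ throughout $B$. In the second case $|u_0|\approx H$, so on $E$ we have $|z|^k\gtrsim|f|\gtrsim H$ and $|\nabla f|\approx|z|^{k-1}\gtrsim H/\delta$. This proves the claim.

On a line parallel to the $z_j$-axis, $f$ is constant or at most $k$-to-one. So the part of $E$ where $|\partial_jf|\gtrsim H/\delta$ meets this line in area $\lesssim\varepsilon^2\delta^2$. Fubini's theorem gives the bound.

(ii) Each shell $\{\lambda/2\le|z|\le\lambda\}$ contains one ball of radius $\lambda/8$, and is covered by boundedly many such balls centred in it. On these balls $Y_B^b\approx r+|u_0|+\lambda^k$, because $f$ oscillates by $\gtrsim\lambda^k$. Apply (i) to them and to the ball that remains at the centre.
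\end{proof}

Three consequences of (ii) will be used. First, the homogeneous parts of $g$ have $N_s$-norms on $B(0,\delta)$ controlled by that of $g$. Second, replacing $\delta$ by $R\delta$ multiplies these norms by at most $CR^C$. Third, let $g$ be homogeneous of degree $l$, and put $j=ik+lb$. If the sum in (ii) has more than one term, then
\begin{equation}\label{eq:hom}
N_s(g;B(0,\delta))^s\approx r^2\sup_{|z|\le1}|g|^s\sum_\lambda\lambda^{e(s)},\qquad e(s)=\frac{sj-2A}{b}.
\end{equation}
Note that $e(p)/p+e(q)/q=e(2)$.

\begin{proposition}\label{prop:suff}
If $1-2/p<\theta$, then $F$ satisfies \textup{(d)}.
\end{proposition}

\begin{proof}
We split a polynomial $g$ as in (d) into boundedly many polynomials $g'$ with
\[
\|e^{-\rho^2}g'\|_p\,\|e^{-\rho^2}g'\|_q\lesssim1 .
\]
This suffices, since each such $g'$ has $J_t(e^{-\rho^2}g')\lesssim1$ for some $t$.

\emph{Step 1: reduction to $\C^m$.} Put $v=(u-u_0)/r$ and $\varrho(z)=|\Psi(z)-\Psi(z_0)|/r$, so that $\rho^2=|v|^2+\varrho^2$. Write
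\[
g=\sum_{0\le i<b}\sum_\nu y^iv^\nu g_{i\nu}(z).
\]
Terms with different $i$ are orthogonal, by the symmetry $y\mapsto e^{2\pi\sqrt{-1}/b}y$. We integrate in $v$ in place of $y$. The Jacobian factor is a constant times $r^2|y|^{2-2b}$. Also $|y|^b=r|v+\xi|$, where $\xi=(u_0+f(z))/r$, and $r(1+|\xi|)=Y^b$. For $\gamma>-2$ and large $L$ we have, uniformly in $\xi$,
\begin{equation}\label{eq:onevar}
\int_{|v|<1}\Big|\sum_\nu c_\nu v^\nu\Big|^2|v+\xi|^\gamma\gtrsim(1+|\xi|)^\gamma\max|c_\nu|^2,\qquad\int_\C\frac{|v+\xi|^\gamma}{(1+|v|)^{L}}\lesssim(1+|\xi|)^\gamma .
\end{equation}
Hence $N_2((1+\varrho)^{-d}g_{i\nu})\lesssim1$. Also $\|e^{-\rho^2}y^iv^\nu g'\|_s\lesssim N_s(e^{-\varrho^2}g')$ for any $g'=g'(z)$. So we may fix $i$ and start from a polynomial $g(z)$ with $N_2((1+\varrho)^{-d}g)\le1$. We seek pieces $g'$ with $N_p(e^{-\varrho^2}g')\,N_q(e^{-\varrho^2}g')\lesssim1$.

\emph{Step 2: homogeneous parts.} Let $\delta_0=|z_0|+r^{1/M}$ and $\eta=r/\delta_0^M\le1$. Then $\varrho\lesssim1/\eta$ on $B(0,\delta_0)$, and
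\begin{equation}\label{eq:incl}
\{\varrho\le R\}\subset B(0,CR\delta_0),\qquad R\ge1 .
\end{equation}
So the homogeneous parts $g_l$ of $g$ satisfy $N_2(g_l;B(0,\delta_0))\lesssim\eta^{-d}$.

The hypothesis $1-2/p<\theta$ implies that for each $j\in S$ the numbers $e(p)$ and $e(q)$ are both positive, both negative, or both zero. In each case \eqref{eq:hom} gives $N_pN_q\lesssim N_2^2$ for $g_l$ on $B(0,\delta_0)$. The same holds when the sum in Lemma \ref{lem:int}(ii) has only one term. Summing over dyadic $R$ by means of \eqref{eq:incl}, we get
\begin{equation}\label{eq:step2}
N_p(e^{-\varrho^2/2}g_l)\,N_q(e^{-\varrho^2/2}g_l)\lesssim\eta^{-2d}.
\end{equation}
This finishes the proof unless $\eta$ is small.

\emph{Step 3: separation of the sheets.} Let $\eta$ be small, so that $|z_0|\approx\delta_0$. Put $B_\omega=B(\omega z_0,\eta|z_0|)$. By \eqref{eq:veronese},
\begin{equation}\label{eq:sheets}
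\varrho\lesssim1\text{ on each }B_\omega,\qquad\min_\omega|z-\omega z_0|\lesssim\eta|z_0|\,\varrho(z).
\end{equation}
Let $K=d+2k$. Choose polynomials $\pi_\omega$ in one variable such that $1-\pi_\omega$ vanishes to order $K$ at $\omega$, while $\pi_\omega$ vanishes to order $K$ at $0$ and at every $\omega'\ne\omega$. Put $\pi_0=1-\sum\pi_\omega$. Evaluate all of them at $\langle z,z_0\rangle/|z_0|^2$, and write
\[
g=\sum_l\pi_0g_l+\sum_\omega\pi_\omega g .
\]
By \eqref{eq:sheets}, $|\pi_0|e^{-\varrho^2/2}\lesssim\eta^K$. So \eqref{eq:step2} gives the required bound for each $\pi_0g_l$.

For the other pieces, write $v_\omega=v_{B_\omega}$ and $Y_\omega=Y_{B_\omega}$. It is enough to show that
\begin{equation}\label{eq:goal}
N_s(\pi_\omega g;\{\varrho\le R\})\lesssim R^Cv_\omega^{1/s-1/2},\qquad R\ge1,\quad s=p,q .
\end{equation}
By Lemma \ref{lem:int}(i), $v_\omega^{1/2}Y_\omega^i\sup_{B_\omega}|g|\lesssim1$ for every $\omega$. Furthermore, $Y_\omega^b\gtrsim\eta|z_0|^k$ and $|Y_\omega^b-Y_{\omega'}^b|\lesssim|z_0|^k$. Hence $\eta^2\lesssim v_{\omega'}/v_\omega\lesssim\eta^{-2}$.

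Suppose first that $R\le c/\eta$, with $c$ small. By \eqref{eq:sheets}, the set $\{\varrho\le R\}$ is covered by the dilated balls $CRB_{\omega'}$. Lemma \ref{lem:int}(i) applies to them and gives
\[
N_s(g;CRB_{\omega'})\lesssim R^Cv_{\omega'}^{1/s-1/2}.
\]
On $CRB_\omega$ we have $|\pi_\omega|\lesssim1$. On the other balls $|\pi_\omega|\lesssim(\eta R)^K$, which absorbs the ratio of $v_{\omega'}^{1/s-1/2}$ to $v_\omega^{1/s-1/2}$. This proves \eqref{eq:goal} in this case.

Suppose now that $R>c/\eta$. Use \eqref{eq:incl} and Lemma \ref{lem:int}(ii) with $\delta=CR\delta_0$. Since $\pi_\omega g$ vanishes to order $K\ge2k$ at $0$, the Schwarz lemma shows that the sum is dominated by its term $\lambda=\delta$. In that term,
\[
\delta\lesssim R^2\eta|z_0|,\qquad Y_\omega^b\lesssim r+|u_0|+\delta^k\lesssim R^CY_\omega^b,\qquad\sup_{|z|\le\delta}|\pi_\omega g|\lesssim R^C\sup_{B_\omega}|g| .
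\]
Again \eqref{eq:goal} follows.
\end{proof}

\begin{proposition}\label{prop:nec}
If $1-2/p\ge\theta$, then neither $P_{\U_F}$ nor $P_{\Omega_F}$ is bounded on $L^p$.
\end{proposition}

\begin{proof}
Here $\theta<1$, so $A>0$. Let $j\in S$ be closest to $A$. Then $e(q)\le0\le e(p)$. Since $S$ contains all nonnegative multiples of $b$, we have $j\le A+b/2<bk$. So $j=ik+lb$ with $i<b$.

Let $W$ be the space of products $y^ig(z)$ with $g$ homogeneous of degree $l$, with a fixed norm $|\cdot|$. The function $|F|$ is invariant under the compact group generated by the maps $(z,y)\mapsto(\xi^bz,\xi^ky)$, $|\xi|=1$, and by multiplication of $y$ by $b$-th roots of unity. Because $j<bk$, averaging against a suitable character of this group projects holomorphic functions onto $W$.

Take $a=0$ and $r$ small. Put $\lambda_1=r^{1/k}$, $\lambda_2=r^{1/M}$ and $n_s^s=r^2\sum\lambda^{e(s)}$, summed over dyadic $\lambda\in[\lambda_1,\lambda_2]$. For $h\in W$ and large $d$, \eqref{eq:hom} and \eqref{eq:onevar} give
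\[
\|h\,\mathbf 1_{\{\rho<1\}}\|_s\approx\|(1+\rho)^{-d}h\|_s\approx n_s|h| .
\]
If $P_{\U_F}$ is bounded, apply (d) to $h\in W$ with $|h|=1/n_2$, and average. We get $h=\sum h_t$ with $h_t\in W$ and
\[
|h_t|\lesssim\beta_t\min(2^{-t}/n_p,\,2^t/n_q),\qquad\sum\beta_t^2\lesssim1 .
\]
Summing in $t$ yields
\begin{equation}\label{eq:test}
n_pn_q\lesssim n_2^2 .
\end{equation}
If $P_{\Omega_F}$ is bounded, use Lemma \ref{lem:nec} to split $w^\nu h$ in the same way, and average over the rotations of $w$ as well. Integration in $w$ gives $\|w^\nu h\|_{L^s(\Omega_F)}\approx\nu^{-1/s}n_s|h|$, where $r=\nu^{-1/2}$. So \eqref{eq:test} holds for these $r$.

The number $T$ of terms in $n_s$ is comparable to $\log(\lambda_2/\lambda_1)$, and it tends to infinity as $r\to0$. If $j<A$, then
\[
n_2^2\approx r^2\lambda_1^{e(2)},\qquad n_q^q\gtrsim r^2\lambda_1^{e(q)},\qquad n_p^p\gtrsim Tr^2\lambda_1^{e(p)},
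\]
so $n_pn_q/n_2^2\gtrsim T^{1/p}$. If $j>A$, the same argument at $\lambda_2$ gives the lower bound $T^{1/q}$. If $j=A$, then $e(p)>0$ and the ratio is $\gtrsim T^{-1}(\lambda_2/\lambda_1)^{e(p)/p}$. Each case contradicts \eqref{eq:test}.
\end{proof}

To pass to the bounded domain we need two known facts.
\begin{itemize}
\item The Bergman kernel of a smooth bounded pseudoconvex domain of finite type is bounded away from the boundary diagonal \cite{Bel,Boa}.
\item Let $\Omega'\subset\Omega$ be pseudoconvex domains that coincide near a smooth boundary point $\xi$ of finite type. Then $K_{\Omega'}-K_\Omega$ is bounded near $(\xi,\xi)$. See \cite{Eng} for bounded domains and \cite[Theorem 1.3]{HHL} in general. The difference is a positive semidefinite kernel, so a bound on the diagonal suffices.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:range}]
Theorem \ref{thm:main} and Propositions \ref{prop:suff} and \ref{prop:nec} settle the case of $\U_F$. It remains to prove that $P^+_{\Omega_F}$ is bounded when $1-2/p<\theta$.

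By the two facts above and the transformation rule, it suffices to show the following. Near each boundary point, a biholomorphic change of coordinates takes $\Omega_F$ to a piece of some $\U(\Phi,F')$, where $F'$ satisfies (d). Note that a smooth function with positive definite Hessian at a point agrees near that point with an admissible function.

If $w\ne0$, put $w=e^{iw'/2}$. The domain becomes $\Im w'>-\log(1-|F|^2)$, and $F'=F$.

If $w=0$ and $z=0$, then $|u|=1$, and $(z,u,w)$ are local coordinates. Putting $u=e^{iw'/2}$ gives the same form with $F'=(w,\Psi(z))$.

If $w=0$ and $z\ne0$, say $z_1\neq0$, put $z=e^{iw'}(1,z')$ and $y=e^{ikw'/b}y'$. The defining inequality becomes
\[
|w|^2+e^{-2k\Im w'}|y'^b-f(1,z')|^2+e^{-2M\Im w'}(1+|z'|^2)^M<1 .
\]
This is equivalent to $\Im w'>\Phi_0(F')$, with $F'=(w,y'^b,z')$ and $\Phi_0$ smooth. The function $\Phi_0$ is strictly plurisubharmonic, because the domain $\{|w|^2+|\xi-f(z)|^2+|z|^{2M}<1\}$ is strongly pseudoconvex where $z\neq0$. A holomorphic change of $w'$ removes the pluriharmonic quadratic terms of $\Phi_0$ and makes its Hessian positive definite.

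In the last two cases $F'$ is a product of an identity map and a Veronese map. By \eqref{eq:veronese}, for each $a$ in the image and each $r$ there are boundedly many congruent products of balls $B_\omega$ such that $\rho\lesssim1$ on $B_\omega$ and $\{\rho\le R\}\subset\bigcup CRB_\omega$ for $R\geq1$. Hence every polynomial $g$ as in (d) satisfies $\|e^{-\rho^2}g\|_s\lesssim|B_\omega|^{1/s-1/2}$. So (d) holds for every $p$, with a single term.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rational}]
Write $\theta=\alpha/\beta$ with integers $0\le\alpha\le\beta$ and $\beta\ge2$. In Theorem \ref{thm:range} take
\[
k=\alpha+\beta,\qquad b=\alpha+2\beta,\qquad m=k-1,\qquad f=z_1^k+\dots+z_m^k .
\]
Then $A=b-k=\beta$, and the least positive element of $S$ is $k\ge A$. So the critical number is $\min(1,k/A-1)=\alpha/\beta$.
\end{proof}

\end{document}
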